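\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bv}{\bar v}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Sym}{Sym}
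\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hgt}{ht}

\title[Rational points and nef anti-canonical class]{Rational points on varieties with nef anti-canonical class over finite fields of large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G05, 14G15, 14G17, 14C20, 14J32}
\keywords{nef anti-canonical class, Calabi--Yau varieties, rational points, finite fields, Seshadri constants}

\begin{document}

\begin{abstract}
For every $n$ there is a constant $p_n$ such that each geometrically integral smooth projective $n$-fold with nef anti-canonical class over a finite field of characteristic $p\geq p_n$ has a rational point. This proves the conjectures of Patakfalvi--Zdanowicz and Bernasconi--Filipazzi in each dimension outside finitely many characteristics. We construct a big class whose local positivity at a generic point is comparable in all directions, and we apply Stepanov's method to it.
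\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Over a finite field, the sign of the canonical class has a strong effect on the existence of rational points. Smooth Fano varieties always have one \cite{Esn03}, and so do torsors under Abelian varieties \cite{Lan55}. Curves of large genus may have none, however large the field is. The following conjecture places all varieties with nef anti-canonical class on the first side of this divide. It is due to Patakfalvi and Zdanowicz when $K_X\sim 0$ \cite{PZ}, and to Bernasconi and Filipazzi in general \cite{BF25}.

\begin{conjecture}
Fix $n$. If $q$ is large enough in terms of $n$, then every geometrically integral smooth projective $n$-fold over $\Fq$ with nef anti-canonical class has an $\Fq$-point.
\end{conjecture}

Bernasconi and Filipazzi treat surfaces. Using the Minimal Model Program (MMP), they also treat $3$-folds with $\kappa=-\infty$, or with $K_X\sim_\QQ 0$ and $b_1\neq 0$, when $p>5$ and $q>19$. The bound on $q$ comes from K3 surfaces, for which the optimal condition $q>11$ was found in \cite{AEKS26}. In higher dimension, this approach would require both the MMP and bounds for the Betti numbers of $K$-trivial varieties in characteristic $p$.

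Our main result holds in every dimension, and its proof uses neither.

\begin{theorem}\label{thm:main}
For every $n$ there is a constant $p_n$ with the following property. Let $X$ be a geometrically integral smooth projective $n$-fold over a finite field $\Fq$ of characteristic $p\geq p_n$. If $-K_X$ is nef, then $X(\Fq)\neq\emptyset$.
\end{theorem}

This covers Calabi--Yau and hyperk\"ahler varieties of any Picard number, with no assumption of ordinarity or liftability. Some lower bound is needed: for $p\geq5$, the Fermat hypersurface of degree $p-1$ in $\mathbb{P}^{p-2}$ has no $\mathbb{F}_p$-point.

We do not prove the conjecture for the finitely many primes $p<p_n$, and our constant $p_n$ is not effective. When $K_X\not\equiv 0$, the proof uses the recent solution \cite{ZV26} of the Jonsson--Musta\c{t}\u{a} conjecture. The case $K_X\equiv 0$ does not depend on it.

\subsection{Balanced classes}

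For a big class $L$, let $\eps(L)$ be its moving Seshadri constant at a generic point. Let $w(L)$ be the supremum of the multiplicities at that point of effective $\QQ$-divisors in the class. We call $L$ \emph{$\rho$-balanced} if $w(L)\leq\rho\,\eps(L)$. This condition is invariant under scaling, and it puts no bound on the degree of an integral polarization. Theorem~\ref{thm:main} follows at once from the next two results.

\begin{theorem}\label{thm:points}
Let $X$ be a geometrically integral smooth projective $n$-fold over $\Fq$, of any characteristic, with $-K_X$ nef. If $X$ has a $\rho$-balanced big line bundle and $q\geq q(n,\rho)$, then $X(\Fq)\neq\emptyset$.
\end{theorem}

\begin{theorem}\label{thm:balanced}
For every $n$ there are constants $\rho_n$ and $p'_n$ with the following property. Every geometrically integral smooth projective $n$-fold with nef anti-canonical class over a finite field of characteristic $p\geq p'_n$ has a $\rho_n$-balanced big line bundle.
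\end{theorem}

The hypothesis on $K_X$ enters mainly through one observation. A Wronskian of sections of $mL$ is a section of $m'L+cK_X$ with $c\geq0$, so asymptotically it is again a section of a multiple of $L$.

For Theorem~\ref{thm:points}, we take sections on $X\times X$ that vanish to high order along the diagonal, and restrict them to the graph of Frobenius. A dimension count in the style of Stepanov and Bombieri \cite{Bom74} shows that the restricted series loses a definite fraction of its volume. If there is no rational point, a construction in a non-Archimedean ball attached to each valuation shows that it loses almost nothing (Section~\ref{sec:points}). Jet estimates on $X\times X$ have also been used recently in characteristic $0$; see \cite{Jet26,Xu26}.

For Theorem~\ref{thm:balanced}, we first show that an unbalanced class determines a fibration with small fibers (Section~\ref{sec:fib}). In characteristic $0$, this principle goes back to \cite{EKL95,HK03,AI20}. If all classes are unbalanced, Brouwer's theorem yields a fibration for which a class from the base becomes big after adding a rigid divisor. We exclude this in Section~\ref{sec:balanced}. There we pass to a bounded birational model of the generic fiber, as Birkar does in \cite{Bir23}, and use Viehweg's self-improvement argument in its Frobenius form (cf.\ \cite{Pat14}).

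\section{Preliminaries}

\subsection{Notation}

\begin{enumerate}
\item We set $k=\overline{\mathbb{F}}_p$, and $q$ and $Q$ are powers of $p$. From now on, $X$ is a smooth connected projective $k$-variety of dimension $n\geq1$ with $-K_X$ nef, and $K=k(X)$. Numerical and $\QQ$-linear equivalence agree over $k$.
\item The letter $C$ denotes positive constants depending only on $n$. Further dependence is indicated, as in $C(R)$.
\item We fix an algebraically closed field $\UU$ of infinite transcendence degree over $k$. A field-valued point of a $k$-variety is \emph{generic} if it lies over the generic point. A non-zero section defined over $k$ vanishes at no generic point.
\item A \emph{model} of $X$ is a projective variety with a birational morphism to $X$. We identify $\QQ$-Cartier divisors with their pull-backs. We write $D\preceq D'$ (resp.\ $D\prec D'$) if $D'-D$ is pseudo-effective (resp.\ big). The moving part of a linear system $\Sigma$, taken on a model where it is free, is $\Mov(\Sigma)$.
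\item For a big line bundle $L$ on $X$, we set $R_m=H^0(X,mL)$.
\item\label{twist} By Fujita vanishing \cite{Kee03}, there is an ample $A_0$ such that $A_0-cK_X$ is free for all $c\geq0$. Given $L$, fix a non-zero section $e$ of some $m_1L-A_0$. Multiplying by $e$ and by a section of $A_0-cK_X$ sends $H^0(mL+cK_X)$ to $R_{m+m_1}$. We call this \emph{untwisting}. Applied to a high power of a section, it changes normalized degrees and orders of vanishing arbitrarily little.
\end{enumerate}

\subsection{Asymptotic invariants}

Let $D$ be a big divisor on a normal projective $k$-variety, and let $x$ be a generic $\UU$-point. Then $\eps(D)$ is the supremum of $l/m$ such that $H^0(mD)$ generates $l$-jets at $x$. The number $w(D)$ is the supremum of $\ord_x(s)/m$ for $0\neq s\in H^0(mD)\otimes\UU$.

Both invariants are homogeneous, monotone and superadditive, so they extend continuously to the big cone. We have $\eps^n\leq\vol\leq w^n$. If $\lambda<\eps(D)$, then $mD$ generates $\lfloor\lambda m\rfloor$-jets for all $m\gg0$. If $D$ is nef, $\eps(D)$ is its Seshadri constant at $x$. We abbreviate $\eps=\eps(L)$.

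For a divisorial valuation $v$ of $K$, let $\sigma_v(L)=\inf\{v(s)/m : s\in R_m\}$. For a section $s$ of $mL+cK_X$ with $c\geq0$, put
\[
\bv(s)=v(s)-m\,\sigma_v(L).
\]
Untwisting shows that $\bv(s)\geq0$.

A \emph{test class} $\alpha$ is a product of $n-1$ nef divisors on a normal model. For a function $\phi$ of divisorial valuations, set $\int\phi\,d\alpha=\sum_G\phi(\ord_G)(G\cdot\alpha)$, where $G$ runs over the prime divisors of that model. For $0\neq s\in R_m$, the number $\deg_\alpha L=\frac1m\int\bv(s)\,d\alpha$ is independent of $s$. It is the supremum of $P\cdot\alpha$ over nef $P\preceq L$. Since $K_X\cdot\alpha\leq0$, we have
\begin{equation}\label{eq:sum}
\int\bv(s)\,d\alpha\leq m\deg_\alpha L\qquad\text{for }0\neq s\in H^0(mL+cK_X),\ c\geq0.
\end{equation}

We use three standard facts.
\begin{enumerate}
\item[(V1)] For every $\delta>0$ there is an ample $P\preceq L$ on a model with $L\cdot P^{n-1}\leq(1+\delta)P^n$ \cite[\S5]{Cut13}.
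\item[(V2)] For a graded linear series $S_\bullet$ we have $\sup_j\Mov(S_j)^n/j^n\geq\limsup_j n!\dim S_j/j^n$. Equality holds if some $S_j$ is birational \cite{KK12}.
\item[(V3)] Call an effective divisor $E$ \emph{$L$-fixed} if $\sigma_G(L)>0$ for each component $G$ of $E$. In this case $H^0(mL+jE)=R_m$ for all $j\geq0$.
\end{enumerate}
For (V3), note that $t\mapsto\sigma_G(L+tE)$ is convex and has slope $\ord_G(E)$ for small $t<0$.

\begin{lemma}\label{lem:isolated}
Let $D$ be a big Cartier divisor on a normal projective $k$-variety. Let $u$ be a generic point that is an isolated base point of a subspace of $H^0(D)\otimes\UU$, with base ideal $\fb\subset\cO_u$. Then there is $j_0$ such that $H^0((j+j_0)D)\otimes\UU$ surjects onto $\cO_u/\fb^j$ for all $j\gg0$.
\end{lemma}

\begin{proof}
Passing to the moving part of $|D|$, we may assume that $D$ is free. Blow up $\fb$, with exceptional divisor $G$. No curve through $u$ lies in the base locus, so $D-G$ is nef. By Fujita vanishing, $H^1(\fb^j(jD+A))=0$ for a fixed ample $A$ and all $j\gg0$. Finally, embed $A$ in some $j_0D$.
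\end{proof}

\subsection{Wronskians}

Let $I$ be the ideal of the diagonal $\Delta\subset X\times X$. The bundle of $l$-jets of a line bundle $D$ has rank $r=\binom{n+l}{n}$ and determinant $rD+\frac{rl}{n+1}K_X$. The determinant of the jets of $r$ sections of $D$ is their \emph{Wronskian of order $l$}. We also use jets modulo $I^{[Q]}$ and modulo $(I^{[Q]})^2$. These bundles have rank $r=Q^n$ and $r=(n+1)Q^n$, and their determinants are again of the form $rD+cK_X$ with $c\geq0$.

\begin{lemma}\label{lem:slope}
There is a dense open set $X^\circ\subset X$ with the following property. If $T\to X$ is a smooth projective curve meeting $X^\circ$, then every line subbundle of $\Sym^i\Omega_X|_T$ has degree at most $4(n+1)\,i\,(L\cdot T)/\eps$.
\end{lemma}

\begin{proof}
Choose $X^\circ$ on which $R_m$ generates $l$-jets, with $l\geq\eps m/2$, for all sufficiently divisible $m$. Let $\ell\subset\Omega_X|_T$ be a line subbundle. Filter the jets by giving weight $2$ to $\ell$ and weight $1$ to the other directions. The jets of weight at most $l$ form a generically generated bundle on $T$, of slope
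\[
m\,L\cdot T+\frac{l}{n+1}\Big(K_X\cdot T-\frac12\deg\ell\Big)+o(l).
\]
This slope is non-negative, so $\deg\ell\leq\mu:=4(n+1)(L\cdot T)/\eps$.

The same bound holds after any Frobenius pull-back. By Serre duality, the pull-back of $T_X|_T$ by the Frobenius of degree $Q$ is globally generated after a twist of degree $Q\mu+O(1)$. Evaluate a line subbundle of $\Sym^i\Omega_X|_T$ on a general section and let $Q\to\infty$.
\end{proof}

\begin{lemma}\label{lem:diagonal}
Let $L$ be $\rho$-balanced and let $\delta>0$. There is $B=B(n,\rho,\delta)$ such that, for $u\gg0$, the space $R_u\otimes R_{Bu}$ contains at least $(1-\delta)\dim R_u$ sections whose leading forms along $\Delta$ are linearly independent over $K$.
\end{lemma}

\begin{proof}
Let $G_i\subset H^0(\Sym^i\Omega_X\otimes(B+1)uL)$ be the space of leading forms of order $i$, and let $r_i$ be its generic rank. Then $G_i=0$ for $i>\rho\eps u$, and $\sum\dim G_i=\dim R_u\cdot\dim R_{Bu}$.

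Take $P$ as in (V1) for a small $\delta'$, and a very ample multiple $H$ of $P$. Filter $G_i$ by the successive orders of vanishing along a general flag of complete intersections of members of $|H|$, ending in a curve $T$. A graded piece of total order $j$ consists of sections of a subbundle of rank $r_i$ of $\Sym^i\Omega_X\otimes((B+1)uL-jH)$ on the normalization of $T$. By Lemma~\ref{lem:slope}, its line subbundles have degree at most $\mu-jH^n$, where $\mu=(B+C\rho)u\,L\cdot T$. So the piece has dimension at most $r_i\max(\mu-jH^n+1,0)$. Summing over the pieces gives
\[
\dim G_i\leq r_i\big((B+C\rho)(1+\delta')u\big)^n\frac{\vol(L)}{n!}(1+o(1)).
\]
Now sum over $i$, and take $B$ large and $\delta'$ small.
\end{proof}

\subsection{Coordinates adapted to a valuation}

Call $L$ \emph{large} if $\eps\geq100n$ and $R_1$ is birational and generates $\lfloor\eps/2\rfloor$-jets at a generic point. All high multiples of a big line bundle are large. In this subsection $L$ is large.

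Fix a basis of $R_1$. Given $v$, choose a basis element $g_0$ with $v(g_0)$ minimal. By Nakayama's lemma, it can be completed to basis elements $g_0,\dots,g_n$ whose Wronskian $J$ of order $1$ has the least valuation among all Wronskians of order $1$ of $R_1$. Put
\[
z_i=g_i/g_0,\qquad\vartheta(v)=\bv(g_0)+\bv(J).
\]

\begin{lemma}\label{lem:theta}
For every test class $\alpha$ we have $\int\vartheta\,d\alpha\leq(C/\eps)\deg_\alpha L$.
\end{lemma}

\begin{proof}
Let $Q\gg0$, $m=\lceil2(n+1)Q/\eps\rceil$ and $r=Q^n$. Let $\cE$ be the direct image of $\cO_X(mL)$ under the $Q$-th power Frobenius. The Frobenius pull-backs of $\cE$ and of its bundle of $1$-jets are the jet bundles of $mL$ modulo $I^{[Q]}$ and modulo $(I^{[Q]})^2$. Both are generically generated by $R_m$. Let $W_0$ and $W_1$ be corresponding non-zero Wronskians. Their degrees in $L$ are $rm$ and $(n+1)rm$.

Fix $v$, and let $x\in X(\cO_v)$ be the tautological point. For a vector bundle $\mathcal G$, let $\Lambda(\mathcal G)\subset\mathcal G_x$ be the lattice of values of $H^0(\mathcal G)\otimes\cO_v$. Let $\Lambda'(\mathcal G)\subset(\Omega_X\otimes\mathcal G)_x$ be the lattice of differentials of those elements that vanish at $x$. Denote their colengths by $\lambda(\mathcal G)$ and $\lambda'(\mathcal G)$. Then
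\[
\lambda(L)=v(g_0),\quad(\lambda+\lambda')(L)=v(J),\quad Q\lambda(\cE)\leq v(W_0),\quad Q(\lambda+\lambda')(\cE)\leq v(W_1).
\]

Let $u$ be a section of $(Q-2m)L-(Q-1)K_X$. The Frobenius trace gives a pairing $\cE\otimes\cE\to L$, $(s,s')\mapsto\Tr(uss')$. By duality, its discriminant has valuation $\nu=r\,v(u)/Q$. The pairing sends $\Lambda(\cE)\otimes\Lambda(\cE)$ to $\Lambda(L)$. By the Leibniz rule, it sends $\Lambda'(\cE)\otimes\Lambda(\cE)$ to $\Lambda'(L)$. Taking determinants, we get
\[
r\lambda(L)\leq2\lambda(\cE)+\nu,\qquad r\lambda'(L)\leq\lambda'(\cE)+n\lambda(\cE)+n\nu.
\]
By Notation~(\ref{twist}), we can choose $u$ with $v(u)=(Q-2m)\sigma_v(L)+o(Q)$. Therefore
\[
\vartheta(v)\leq\frac{\bv(W_1)+(n+3)\,\bv(W_0)}{rQ}+o(1).
\]
On a given model, $\vartheta$ is non-zero at only finitely many prime divisors. Apply \eqref{eq:sum} and let $Q\to\infty$.
\end{proof}

\begin{lemma}\label{lem:taylor}
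Let $D^I$ denote the Hasse derivatives with respect to $z_1,\dots,z_n$. For $s\in R_j$ we have $v\big(D^I(s/g_0^j)\big)\geq-(j+2n|I|)\,\vartheta(v)$.
\end{lemma}

\begin{proof}
Put $d=g_0^{n-1}J$. It suffices to show that $g_0^j\,d^{\,2|I|}D^I(s/g_0^j)$ is a regular section on $X$, since then its $\bv$ is non-negative.

Near the generic point of a prime divisor of $X$, trivialize $L$ and choose \'etale coordinates $y$. In terms of a formal increment $\eta$, the series $g_0^j\cdot(s/g_0^j)(y+g_0\eta)$ has regular coefficients. So does $\Phi(\eta)=g_0\cdot(z(y+g_0\eta)-z(y))$, and the linear part of $\Phi$ has determinant $d$ up to a unit. By the formal inverse function theorem, $\eta$ is a power series in $\Phi/d^2$ with regular coefficients. The claim follows by substitution.
\end{proof}

\begin{corollary}\label{cor:fixed}
If $G$ is an $L$-fixed prime divisor on $X$, then $\vartheta(\ord_G)\geq1/(2n)$.
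\end{corollary}

\begin{proof}
Put $v=\ord_G$ and $\sigma=\sigma_v(L)>0$. Suppose that $\bv(g_0)>0$. Then some $s/g_0^j$ has a pole along $G$. Its $i$-th Hasse derivative transverse to $G$ has a pole of order greater than $i$ for infinitely many $i$. The $z_i$ are regular along $G$, so Lemma~\ref{lem:taylor} and the chain rule give $2n\vartheta(v)\geq1$.

If $\bv(g_0)=0$, then $\sigma$ and $\vartheta(v)$ are integers. If $\vartheta(v)=0$, then $|L-\sigma G|$ is free and unramified at the generic point of $G$. Thus $G$ is not in the augmented base locus of $L-\sigma G$. This contradicts $\sigma_v(L-\sigma G+tG)=t$ for $0\leq t\leq\sigma$.
\end{proof}

\section{Rational points on varieties with a balanced class}\label{sec:points}

In this section, $X$ and $L$ are defined over $\Fq$, and $X(\Fq)=\emptyset$. Replacing $L$ by a multiple, we assume that it is large and that $\eps\geq q$. We choose the basis of $R_1$ over $\Fq$. Let $F\colon X\to X$ be the $k$-linear Frobenius, and let $\Gamma=\{(x,Fx)\}$ be its graph.

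A \emph{$v$-field} is a complete discretely valued extension $\cK$ of $(K,v)$. We write $\cO$ for its valuation ring and $x\in X(\cK)$ for the tautological point. Both $x$ and $Fx$ are generic. For $s\in R_m\otimes\cO$, put $\bv(s(Fx))=v(s(Fx))-qm\,\sigma_v(L)$. If $s$ is defined over $\Fq$, this equals $q\,\bv(s)$.

We first construct sections that vanish to high order at $x$ and are not small at $Fx$.

\begin{proposition}\label{prop:local}
Let $d\geq1$ be an integer. There is a function $\gamma\geq0$ of divisorial valuations with the following properties.
\begin{enumerate}
\item[(a)] For every test class, $\int\gamma\,d\alpha\leq(C(d)+q/d)\deg_\alpha L$.
\item[(b)] For every $v$ and $\delta>0$, there are a $v$-field and, for all $M\gg0$, a section $s\in R_M\otimes\cO$ with $\ord_x s\geq\eps M/30$ and $\bv(s(Fx))\leq(\gamma(v)+\delta)M$.
\end{enumerate}
\end{proposition}

\begin{proof}
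Put $l'=\lfloor\eps/2\rfloor$, $m=4d$ and $l=ml'$, so that $l\geq\eps m/3\geq m$. Put $r=\binom{n+l}{n}$ and $r'=\binom{n+l'}{n}$, so that $r\leq m^nr'$. Fix non-zero Wronskians over $\Fq$: let $W$ be one of order $l$ of $R_m$, and let $W'$ be one of order $l'$ of sections $h_1,\dots,h_{r'}\in R_1$. Define
\[
\gamma=C(d)\,\eps\Big(\vartheta+\frac{\bv(W)}{rl}\Big)+q\,\frac{\bv(W')}{r'm}+q\,\vartheta.
\]
Property (a) follows from \eqref{eq:sum} and Lemma~\ref{lem:theta}. To prove (b), fix $v$ and a rational number $\tau$ slightly larger than $2n\vartheta(v)+\bv(W)/(rl)$. Choose a $v$-field containing an element $t$ with $v(t)=\tau$.

\textbf{Step 1:} We construct a ball around $x$.

Put $\zeta=(z-z(x))/t$. For $s\in R_j\otimes\cO$, let $\hat s$ be the Taylor series of $s/g_0^j$ at $x$. By Lemma~\ref{lem:taylor},
\begin{equation}\label{eq:hat}
t^j\hat s\in\cO[[\zeta]].
\end{equation}
Since $R_1$ is birational, $\cK(X)$ embeds in the fraction field of $\cO[[\zeta]]$. Consider $\mathbb{P}^n_\cO$ with affine coordinates $\zeta$, and let $\mathcal Y$ be its normalization in $\cK(X)$. The embedding gives a section of the finite map $\mathcal Y\to\mathbb{P}^n_\cO$ over $\cO[[\zeta]]$. The completed local rings of $\mathcal Y$ are normal domains. Hence $\widehat\cO_{\mathcal Y,o}=\cO[[\zeta]]$, where $o$ is the specialization of $x$.

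\textbf{Step 2:} We show that $Fx$ does not specialize to $o$.

Suppose it does. Then $v(z_i(x)^q-z_i(x))>\tau$ for all $i$, so there is $a\in\Fq^n$ with $v(z_i(x)-a_i)>\tau$. Let $f=s/g_0$, with $s\in R_1$ defined over $\Fq$. Re-expand $\hat s$ as a series $\phi$ in $z-a$. This series is algebraic over $k(z)$. So it has finitely many conjugates under $\operatorname{Aut}(\overline\cK/k)$, and its coefficients lie in $k$.

Let $\phi'$ be obtained by raising the coefficients of $\phi$ to the $q$-th power. Since $f(Fx)=f(x)^q$, the algebraic series $\phi-\phi'$ vanishes at $z(Fx)$. The coordinates of this point are algebraically independent over $k$, so $\phi=\phi'$. Thus $\Fq(X)$ embeds in the fraction field of $\Fq[[z-a]]$, which has an $\Fq$-valued place. As $X$ is proper, this gives an $\Fq$-point, a contradiction.

\textbf{Step 3:} We define two linear systems.

Put $\varpi=t^{32m^n}$ and $\xi=\zeta/\varpi$. Consider $r'$-tuples in $R_m\otimes\cO$ in which at least half of the members vanish to order at least $l/2$ at $x$. Let $\Sigma_1$ be the $\cO$-module generated by their Wronskians of order $l'$. Let
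\[
\Sigma_2=\varpi^{2r'l}\,W'\cdot(R_{r'(m-1)}\otimes\cO).
\]
Both consist of sections of one line bundle $D=r'mL+cK_X$. Since $l'\leq l/4$, the elements of $\Sigma_1$ vanish at $x$ to order at least $r'l/8\geq r'm\,\eps/24$.

\textbf{Step 4:} Let $y$ be a point over a complete valued extension of $\cK$. Assume that it specializes to $o$ and that $\min_i v(\xi_i(y))=0$. We show that $v(\Sigma_1(y))\leq v(\Sigma_2(y))$.

Let $\Lambda\subset\cO[\zeta]/(\zeta)^{l+1}$ be the lattice of the series $t^m\hat s$, for $s\in R_m\otimes\cO$. Write $W$ in the trivializations given by $g_0$ and by $d\zeta_1\wedge\dots\wedge d\zeta_n=t^{-n}J/g_0^{n+1}$. This shows that the colength of $\Lambda$ is at most
\[
rm\tau+\bv(W)+rl\,\bv(g_0)+rl\tau\leq4rl\tau.
\]
So at most $r'/2$ elementary divisors of $\Lambda$ have valuation greater than $8m^nl\tau=v(\varpi^{l/4})$. Thus there is a saturated submodule $\Lambda_0$ of $\cO[\zeta]/(\zeta)^{l+1}$, of corank at most $r'/2$, with $\varpi^{l/4}\Lambda_0\subset\Lambda$.

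Let $V$ be the $\cO$-span of the monomials $\xi^I$ with $l/2\leq|I|\leq3l/4$. If $f\in V\cap(\Lambda_0\otimes\cK)$, then $\varpi^lf\in\Lambda$. So there is $s\in R_m\otimes\cO$ with
\[
\ord_xs\geq l/2\quad\text{and}\quad t^m\varpi^{-l}\hat s\equiv f\pmod{\varpi\,\cO[[\xi]]}.
\]
Some $\xi_i(y)$ is a unit, so $V$ generates the integral $l'$-jets at $y$ in the coordinates $\xi$. We therefore find $\lceil r'/2\rceil$ such sections $s$ for which the jets of $t^m\varpi^{-l}\hat s$ are part of a basis of the integral jets.

The jets of the $t\,\hat h_i$ are integral by \eqref{eq:hat}. The colength of their span does not increase in the quotient by this partial basis. Completing our sections by suitable $g_0^{m-1}h_i$, we get
\[
v(\Sigma_1(y))\leq r'l\,v(\varpi)+v(W'(y))+r'\tau
\]
in the trivializations given by $g_0$ and $\xi$. In the same trivializations, \eqref{eq:hat} gives $v(\Sigma_2(y))\geq2r'l\,v(\varpi)+v(W'(y))-r'm\tau$. This proves the claim.

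\textbf{Step 5:} We glue the two systems.

Blow up $\mathcal Y$ along the $o$-primary ideal $(\zeta,\varpi)$. The special fiber of the blow-up has an open subset $U\simeq\mathbb{A}^n$ with coordinates $\xi$. Let $\mathcal X$ be the normalized graph of the birational map from this blow-up to $X_\cO$. On $\mathcal X$, let $\fb_1\subset\fb_2$ be the integral closures of the base ideals of $\Sigma_1$ and of $\Sigma_1+\Sigma_2$.

By Step 4 and the valuative criterion for integral closure, the support $Z$ of $\fb_2/\fb_1$ has no point over $U\setminus\{0\}$. Since $\cO$ is complete, $Z=Z_1\sqcup Z_2$, where the special fiber of $Z_1$ lies over $0\in U$ and that of $Z_2$ lies outside $U$. Let $\fb$ equal $\fb_1$ away from $Z_2$ and $\fb_2$ away from $Z_1$. Then $\fb=\fb_1$ along the closure of $x$. By Step 2, $\fb=\fb_2$ along the closure of $Fx$.

The line bundle $\mathcal L=\fb\cdot D$ on the blow-up of $\fb$ is nef over $\cO$. Indeed, on a higher model it equals $\Mov(\Sigma_1)+G$, where $G$ is effective and lies over $Z_2$. Near $G$ it equals $\Mov(\Sigma_1+\Sigma_2)$.

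Let $\mathcal H$ be ample on this blow-up. The blow-up is isomorphic to $X_\cK$ near the generic point $Fx$. So there is a map from $\mathcal H$ to a multiple of $L$ that does not vanish at $Fx$. For each $j$, a multiple $i(j\mathcal L+\mathcal H)$ is globally generated. Its sections give sections on $X_\cO$ that vanish to order at least $ijr'l/8$ at $x$. One of them has valuation at most $ij\,v(\Sigma_2(Fx))+O(i)$ at $Fx$. Moreover,
\[
\frac{\bv(\Sigma_2(Fx))}{r'm}\leq C(d)\,\eps\tau+q\,\frac{\bv(W')}{r'm}+q\,\vartheta(v).
\]
Take $j\gg0$ and untwist. Powers of the resulting section, multiplied by bounded powers of $g_0$, give (b).
\end{proof}

For an integer $A$, let $\mathcal S_j\subset R_{Aj}\otimes R_j$ be the space of sections vanishing to order at least $\eps j/100$ along $\Delta$. Let $S_j\subset R_{(A+q)j}$ be its restriction to $\Gamma\simeq X$, and put $P_j=\Mov(S_j)/j$.

\begin{proposition}\label{prop:lower}
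For every $d$ there is $A=A(n,d)$ such that $\sup_jP_j^n\geq\lambda^n\vol(L)$, where $\lambda=q-3q/d-C(d)$, provided that $\lambda>0$.
\end{proposition}

\begin{proof}
For $M\gg0$, put $m'=\lfloor M/(100d)\rfloor$, $l=\lfloor\eps M/30\rfloor-1$ and $l'=\lfloor\eps m'/2\rfloor$. Let $r$ and $r'$ be the ranks of the bundles of $l$-jets and $l'$-jets. Then $r\leq C(d)r'$.

Given $r+r'$ elements of $R_{M+m'}$, take the determinant of their $l$-jets at the first point of $X\times X$ and their $l'$-jets at the second. Up to canonical twists, this is a section of bidegree $(r(M+m'),r'(M+m'))$. Column operations make $r'$ of the $l$-jets vanish. Hence the determinant vanishes along $\Delta$ to order at least $r'(l-l')\geq r'(M+m')\eps/40$.

Fix non-zero Wronskians over $\Fq$: let $W$ be one of order $l$ of $R_{M+m'}$, and $W'$ one of order $l'$ of $R_{m'}$. Let $s$ be as in Proposition~\ref{prop:local}(b). Take as columns those of $W$, together with $s$ times those of $W'$. At $(x,Fx)$ the matrix is block triangular, with determinant $W(x)\,s(Fx)^{r'}\,W'(Fx)$. By multilinearity, some determinant with columns defined over $k$ has no larger valuation there.

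Take powers, untwist in both variables, and multiply by a power of $g_0$ in the first variable. For a suitable $A=A(n,d)$, the result lies in some $\mathcal S_j$. Let $\alpha$ be a test class and let $\mathcal G$ be a finite set of prime divisors on its model. By Proposition~\ref{prop:local}(a), \eqref{eq:sum} and Lemma~\ref{lem:theta}, for sufficiently divisible $j$ we have
\[
\frac1j\sum_{G\in\mathcal G}\overline{\ord}_G(S_j)\,(G\cdot\alpha)\leq\Big(C(d)+\frac{3q}{d}\Big)\deg_\alpha L.
\]
In particular, some $S_{j_0}$ is non-zero. Take for $\mathcal G$ the set of $G$ with $\overline{\ord}_G(S_{j_0})>0$. Since $S_\bullet$ is a graded series, the other divisors do not contribute when $j_0$ divides $j$. Hence
\[
\sup_jP_j\cdot\alpha\geq\lambda\deg_\alpha L\geq\lambda\,P\cdot\alpha
\]
for every test class $\alpha$ and every nef $P\preceq L$.

The $P_j$ increase with respect to divisibility. So taking $\alpha=P_j^i\cdot P^{n-1-i}$ gives
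\[
\sup_jP_j^{i+1}\cdot P^{n-1-i}\geq\lambda\sup_jP_j^i\cdot P^{n-i}.
\]
Thus $\sup_jP_j^n\geq\lambda^nP^n$, and (V2) concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
Suppose that $X(\Fq)=\emptyset$. Choose $\delta$, then $B$ as in Lemma~\ref{lem:diagonal}, and then a rational $\theta>0$, all depending only on $n$ and $\rho$, such that
\[
\kappa^n:=\frac{(1+B\theta)^n-(100\rho)^{-n}}{1-\delta}<1.
\]
Choose $d$ with $1-3/d>\kappa$, and $A$ as in Proposition~\ref{prop:lower}.

Let $u=\theta j$. The flat map $F\times1$ pulls $\Delta$ back to $\Gamma$. So Lemma~\ref{lem:diagonal} gives $(1-\delta)\dim R_u$ elements of $R_{qu}\otimes R_{Bu}$ whose leading forms along $\Gamma$ are independent over $k(\Gamma)$. Multiply them by elements of $(R_j\otimes1)\mathcal S_j$ that restrict to a basis of $R_jS_j$. The products are linearly independent, as their leading forms along $\Gamma$ show.

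The products lie in $R_{(A+1)j+qu}\otimes R_{j+Bu}$ and vanish to order at least $\eps j/100$ along $\Delta$. Over the generic point of the first factor, this vanishing imposes at least $(\eps j/100)^n/n!$ independent conditions on $R_{j+Bu}$. A subspace of $R_a\otimes R_b$ whose span in $K\otimes R_b$ has rank $r$ has dimension at most $r\dim R_a$. Therefore
\[
(1-\delta)\dim R_u\cdot\dim(R_jS_j)\leq\dim R_{(A+1)j+qu}\cdot\Big(\dim R_{j+Bu}-\frac{(\eps j/100)^n}{n!}\Big).
\]
We have $\vol(L)\leq(\rho\eps)^n$, and $R_jS_j$ is birational. By (V2),
\[
\sup_jP_j^n\leq\kappa^n\big(q+(A+1)/\theta\big)^n\vol(L).
\]
For $q$ large in terms of $n$ and $\rho$, this contradicts Proposition~\ref{prop:lower}.
\end{proof}

\section{Fibrations attached to unbalanced classes}\label{sec:fib}

A \emph{fibration} is a dominant rational map $\pi\colon X\dashrightarrow Y$ to a normal projective variety such that $K_0=k(Y)$ is algebraically closed in $K$. We write $f$ for its relative dimension and $Z_x$ for the reduced fiber through a generic point $x\in X(\UU)$. If $N$ is a $\QQ$-Cartier divisor on $Y$, then $N_X$ denotes the push-forward of $\pi^*N$ to $X$.

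Let $\Bs(x,\lambda)\subset X_\UU$ be the common zero locus of all $s\in R_m\otimes\UU$, for all $m$, with $\ord_xs>\lambda m$.

\begin{theorem}\label{thm:fib}
There is a function $C_0(R)$, depending only on $n$, with the following property. For every function $T(R)$ there are positive constants $R_1$, $p_1$ and $c_1$ such that the following holds. Let $p\geq p_1$, and let $L$ be a big $\QQ$-divisor with $w(L)>R_1\eps(L)$. Then there are an integer $R\leq R_1$, a separable fibration $\pi\colon X\dashrightarrow Y$ with $0<f<n$, and an ample $\QQ$-divisor $N$ on $Y$ such that:
\begin{enumerate}
\item[(a)] $N_X\preceq L$ and $\eps(N)\geq T(R)\,\eps(L)$;
\item[(b)] some effective $\QQ$-divisor in the class $N_X$ has multiplicity at least $c_1w(L)$ at $x$;
\item[(c)] $P^f\cdot Z_x\leq C_0(R)\,\eps(L)^f$ for every nef $P\preceq L$; and
\item[(d)] $\Bs(x,\lambda)=Z_x$ near $x$ whenever $R\leq\lambda/\eps(L)\leq16R$.
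\end{enumerate}
\end{theorem}

The next lemma replaces the differentiation argument of \cite{EKL95}, which needs characteristic $0$.

\begin{lemma}\label{lem:diff}
Let $R\geq1$, and let $x$ and $y$ be generic points with $y\in\Bs(x,R\eps)$. Then every $0\neq s\in R_m\otimes\UU$ satisfies $\ord_xs\leq CR(\eps m+\ord_ys)$. In particular, $\Bs(y,R\eps)\subset\Bs(x,2CR^2\eps)$.
\end{lemma}

\begin{proof}
We may replace $s$ by a high power. Put $l=\lceil2n(\eps m+\ord_ys)\rceil$, $m'=\lceil2l/\eps\rceil$ and $r=\binom{n+l}{n}$. The space $sR_{m'}$ spans at least half of the $l$-jets at $y$. So some Wronskian of $R_{m+m'}\otimes\UU$, with at least half of its columns in $sR_{m'}$, does not vanish at $y$. Its degree in $L$ is at most $Crl/\eps$, and its order at $x$ is at least $r(\ord_xs-l)/2$. After untwisting, the condition $y\in\Bs(x,R\eps)$ gives $\ord_xs\leq CRl$.
\end{proof}

\begin{lemma}\label{lem:gap}
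Let $g$ be a function with $g(R)\geq R$. There is $R_1=R_1(n,g)$ with the following property. For every big $L$, there are an integer $R\leq R_1$ and a fibration with $f\geq1$ such that $\Bs(x,R\eps)=\Bs(x,g(R)\eps)=Z_x$ near $x$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:isolated}, $\Bs(x,2\eps)$ has positive dimension at $x$. Start from $R=2$ and iterate $R\mapsto R'=\lceil2Cg(R)^2\rceil$. Within $n$ steps we find $R$ such that $\Bs(x,R\eps)$ and $\Bs(x,R'\eps)$ have the same dimension $f$ at $x$.

Let $Z\ni x$ be an $f$-dimensional component of $\Bs(x,R\eps)$, and let $y\in Z$ be generic over $\overline{k(x)}$. Let $Z'\ni y$ be a component of $\Bs(y,g(R)\eps)$, and let $y'\in Z'$ be generic over $\overline{k(x,y)}$. The closure of $y'$ over $\overline{k(x)}$ contains $Z'$, hence $y$, hence $Z$. By Lemma~\ref{lem:diff}, it lies in $\Bs(x,R'\eps)$. So it equals $Z$, and $Z'\subset Z$.

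All generic points are conjugate under $\operatorname{Aut}(\UU/k)$. It follows that near any generic point $x$ the two loci in the statement agree and have a single component $Z_x$. Moreover, $Z_y=Z_x$ for $y$ generic in $Z_x$.

By uniqueness, the field of definition of $Z_x$ is purely inseparable over a subfield of $k(x)\simeq K$. Let $K_0$ be the algebraic closure of this subfield in $K$. An automorphism of $\UU$ sending $x$ to $y$ preserves $Z_x$. So $x$ is generic in $Z_x$ over $\overline{K_0}$, and $Z_x$ is the reduced fiber of the fibration defined by $K_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fib}]
Apply Lemma~\ref{lem:gap} with a function $g(R)\geq16R$ that is large compared with $T(R)$ and with the constants $C(R)$ below. These constants do not depend on $g$. This gives (d), and $f<n$ because $w(L)>R_1\eps$. Write $Z=Z_x$ and $u=\pi(x)$, and let $y\in Z$ be generic over $\overline{k(x)}$.

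Choose $m_0$ such that $R_{m_0}$ generates jets of order at least $\eps m_0/2$. We also require sections $s_i\in R_{m_0}\otimes\UU$, of order greater than $g(R)\eps m_0$ at $x$, that cut out $Z$ near $x$, and a section of order at least $w(L)m_0/2$.

By flattening, we may choose $Y$ and a model $X'$ such that $X'\to Y$ is a flat morphism and $\Mov(R_{m_0})$ is free on $X'$. Let $P\prec3L$ be the sum of $\Mov(R_{m_0})/m_0$, a small ample divisor, and any given nef divisor $\preceq L$. The chosen sections give sections of multiples of $P$, and Lemma~\ref{lem:diff} applies to all such sections. Below, $m$ is large and divisible.

\textbf{Step 1:} We prove (c).

Let $\Sigma_m\subset H^0(mP)\otimes\UU$ consist of the sections of order at least $\eps m$ along $Z$. By Lemma~\ref{lem:diff}, it contains every section of order at least $C(R)\eps m$ at $x$. So it has codimension at most $C(R)(\eps m)^n$, and $Z$ is a component of its base locus. Put $M_m=\Mov(\Sigma_m)/m$. By (V2), $\sup M_m^n\geq P^n-C(R)\eps^n$.

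Now cut by $f$ general members of a multiple of $P$. The intersection points with $Z$ become isolated base points of order at least $\eps m$. Hence
\[
M_m^n\leq P^f\cdot M_m^{n-f}\leq P^n-\eps^{n-f}(P^f\cdot Z).
\]
Therefore $P^f\cdot Z\leq C(R)\eps^f$.

\textbf{Step 2:} We bound orders of vanishing on the scheme-theoretic fiber $X'_u$.

The Seshadri constant of $P$ at $x$ is at least $\eps/2$. By Step 1, a non-zero section of $mP|_Z$ has order at most $C(R)\eps m$ at $x$. The scheme $X'_u$ has no embedded points. So $\cO_{X'_u}$ has a finite filtration whose quotients embed in sums of copies of a fixed multiple of $P|_Z$. By the Artin--Rees lemma, a non-zero section of $mP|_{X'_u}$ also has order at most $l_m:=C(R)\eps m$ at $x$.

The bundle $\cE_m=\pi_*\cO(mP)$ is globally generated. Let $e_1,\dots,e_{r_m}\in H^0(mP)$ be a basis of its generic fiber. We have just shown that their relative $l_m$-jets are independent over $K$. So there are $K_0$-linear differential operators $D_i$ of order at most $l_m$, with coefficients in $K$, such that $D_i(e_j)=\delta_{ij}$. Consequently,
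\begin{equation}\label{eq:coeff}
\text{if }s=\sum c_ie_i\text{ with }c_i\in\cO_{Y,u},\text{ then }\ord_xc_i\geq\ord_xs-l_m.
\end{equation}

\textbf{Step 3:} We construct $N$.

Put $N_m=c_1(\cE_m)/(mr_m)$. By Riemann--Roch on the preimages of curves, $N_m$ converges to an ample class. Fix a large $m$, and put $N=N_{2m}$. Then $N\preceq2N_{m'}$ for all large $m'$.

Let $s\in H^0(mP)\otimes\UU$ have order at least $\lambda m$ at $x$. Let $u'$ be a generization of $u$ such that $s$ does not vanish identically on the reduced fiber over $u'$. Then $s\colon\cE_m\to\cE_{2m}$ is injective at $u'$. Complete the $se_i$ to a basis at $u'$ by global sections. By \eqref{eq:coeff}, the determinant defines an effective divisor in the class $N$. It avoids $u'$, and its pull-back has multiplicity at least $(\lambda-C(R)\eps)/C$ at $x$. With $\lambda=w(L)/2$, this gives (b), up to the rescaling in Step 4.

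The preimage of a curve through $u$ is irreducible and strictly contains $Z$. So some $s_i$ does not vanish on it. We thus obtain a linear system in a multiple of $N$ that has $u$ as an isolated base point, and whose normalized order at $x$ is at least $2t\eps$, where $t=g(R)/C$. Let $\fb$ be its base ideal at $u$. By Lemma~\ref{lem:isolated}, for large divisible $a$ there is a power $\fb_a$ of $\fb$ such that
\begin{equation}\label{eq:span}
H^0(aN)\otimes\UU\to\cO_{Y,u}/\fb_a\text{ is surjective},\qquad\ord_x\fb_a\geq t\eps a.
\end{equation}

\textbf{Step 4:} We show that $N_X\preceq C(R)L$.

Let $Q\gg0$ and $K_1=K^QK_0$. Note that $K\otimes_{K^Q}\UU=\cO_{X,x}/\fm_x^{[Q]}$. By \eqref{eq:span}, there is a basis $n_1,\dots,n_d$ of $K_1$ over $K^Q$ inside $H^0(aN)$, with $a\leq2nQ/(t\eps)$.

Now let $m$ be the largest divisible integer with $l_m<Q$. We have $K\otimes_{K_1}\UU=\cO_{X'_u,x}/\fm_x^{[Q]}$. So $e_1,\dots,e_{r_m}$ are independent over $K_1$, by Step 2. They also generate the $\lfloor\eps m/3\rfloor$-jets of $X'_u$. Comparing values of the Hilbert--Samuel function, we get $[K:K_1]\leq C(R)r_m$. Equivalently, $Q^n\leq C(R)\,d\,r_m$.

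Take $m''\leq C(R)m$ such that $m''P$ generates $nQ$-jets. Multiply the products $e_in_j$ by a fixed section of $(m''-m)P$. They are independent over $K^Q$, and we complete them to a basis by sections of $m''P+a\pi^*N$. Their Wronskian $W$ modulo $I^{[Q]}$ is a non-zero section of $Q^n(3m''L+aN_X)+cK_X$.

Changing the $e_i$ by a matrix in $\mathrm{GL}_{r_m}(K_0)$ multiplies $W$ by the $d$-th power of its determinant. Near the image of any prime divisor of $X$, we may change the $e_i$ to a local basis of $\cE_m$, and the new Wronskian is still regular there. So $W$ is divisible by $(e_1\wedge\dots\wedge e_{r_m})^d$. Hence
\[
d\,r_m\,m\,(N_m)_X\preceq Q^n(3m''L+aN_X).
\]
This gives $N_X\preceq C(R)L+(C(R)/t)N_X$. As $t$ is large, $N_X\preceq C(R)L$.

\textbf{Step 5:} We show that $\pi$ is separable.

Suppose not. Then the kernel of $\Omega_{K_0}\otimes K\to\Omega_K$ is non-zero. We claim that it is not defined over $K_0$. If it were, its annihilator would consist of the derivations of $K_0$ that extend to $K$. These would form a proper restricted Lie subalgebra of the derivations of $K_0$. By Jacobson's correspondence, some element of $K_0\setminus K_0^p$ would then be a $p$-th power in $K$, which is impossible.

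Since $K_0$ is algebraically closed in $K$, the kernels at $x$ and at $y$ are different. Choose $\phi\in\fm_u$ whose differential vanishes on $X$ at $x$ but not at $y$. Modulo $\fm_x^{[p]}$, the function $\phi$ is a polynomial without constant or linear term in a $p$-basis of $K^pK_0$ over $K^p$, chosen in $K_0$ and centered at $u$. Subtracting this polynomial, we get $\ord_x\phi\geq p$ and $\ord_y\phi=1$.

By Step 4, Lemma~\ref{lem:diff} applies to sections of multiples of $N$, with a constant $C(R)$. It gives $\ord_y\fb_a\geq t'\eps a$, where $t'=t/C(R)-C(R)\leq t$. Put $j=\lfloor t'\eps a/p\rfloor$. By \eqref{eq:span}, some section of $aN$ is congruent to $\phi^j$ modulo $\fb_a$. It has order at least $pj$ at $x$ and order $j$ at $y$. Lemma~\ref{lem:diff} now gives $t'\leq C(R)(1+t'/p)$. This is false when $t$ and $p$ are large.

Thus $\pi$ is smooth at $x$, and \eqref{eq:span} gives $\eps(N)\geq t\eps$. Dividing $N$ by the constant of Step 4, we obtain (a) and (b).
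\end{proof}

\section{Existence of balanced classes}\label{sec:balanced}

\subsection{A uniform estimate for test ideals}

Let $S$ be a smooth geometrically integral projective variety of dimension $f$ over a finitely generated extension $K_0$ of $k$. Let $H'$ be a very ample divisor on $S$, and write $A(v)$ for the log discrepancy over $S$.

Let $M$ be a nef Cartier divisor on a normal model of $S$, with push-forward $M_S$. Put $v(M)=v(M_S-M)\geq0$. Let $\fa_i\subset\cO_S$ be the base ideal of the subsystem $|i(M+H')|$ of $|i(M_S+H')|$. Since $M+H'$ is nef and big, $v(\fa_\bullet)=v(M)$.

Let $\tau_m=\tau(\fa_\bullet^m)$ be the asymptotic test ideal on $\overline S=S_{\overline{K_0}}$. By \cite{HY03,Mus13}, the sheaf $\tau_m(K_S+m(M_S+H')+(f+1)H')$ is globally generated, and
\begin{equation}\label{eq:tau}
m\,v(M)-A(v)<v(\tau_m)\leq m\,v(M)
\end{equation}
for divisorial $v$. The same statements hold for the test ideals computed on $S$ itself.

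We need the following result in characteristic $0$. A minimizer exists by \cite{JM12}, and it is quasi-monomial by \cite{ZV26}.

\begin{theorem}[{\cite{JM12,ZV26}}]\label{thm:JM}
Let $\fc_\bullet$ be a graded sequence of ideals and $\mathfrak q$ a non-zero ideal on a smooth complex variety. If the infimum of $(A(v)+v(\mathfrak q))/v(\fc_\bullet)$ over divisorial $v$ is finite, then it is attained by a quasi-monomial valuation.
\end{theorem}

\begin{proposition}\label{prop:threshold}
For every $d$ there are $\gamma\in(0,1)\cap\QQ$ and $p_0$ with the following property. Let $p\geq p_0$, and let $\Theta$ and $B$ be effective integral divisors on $S$. Assume that $f$ and the $H'$-degrees of $S$, $M_S$, $\Theta$ and $B$ are at most $d$. Assume also that
\begin{equation}\label{eq:canonical}
v(M)\leq A(v)+v(\Theta)-1
\end{equation}
for every divisorial valuation $v$ over $K_0$. Then there is $j\geq1$ such that $\cO(-\Theta)\subset\tau\big(\tau_{j+1}^{1/j}\cdot\cO(-\gamma B)\big)$ on $\overline S$.
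\end{proposition}

If $M\equiv0$, then $\tau_m=\cO$ and any $\gamma<1/d$ works. So Theorem~\ref{thm:JM} is not needed when $K_X\equiv0$.

\begin{proof}
Suppose the statement fails for a sequence of data with $p\to\infty$ and $\gamma\to0$. Let $\mathbf K\subset\mathbf K'$ be the ultraproducts of the fields $K_0\subset\overline{K_0}$, for a non-principal ultrafilter. Then $\mathbf K'\simeq\mathbb{C}$. By the degree bounds, $S$, $\Theta$ and $B$ have limits over $\mathbf K$, and each $\tau_m$ has a limit over $\mathbf K'$. We keep the same notation for the limits.

Let $v$ be a divisorial valuation on $S_{\mathbf K'}$. We claim that the corresponding valuations satisfy \eqref{eq:canonical} for almost all members of the sequence. This needs proof, because they may be inseparable over $K_0$.

The restriction of $v$ to $\mathbf K(S)$ is either trivial or equal to $e\ord_G$, where $e\geq1$ and $G$ is a prime divisor on a smooth projective model $S_1\to S$ over $\mathbf K$. In the first case put $S_1=S$. Consider the corresponding models in the sequence. If $M$ does not descend near a point $\xi\in S_1$, then $\ord_\xi(M_{S_1}-M)>0$ by the negativity lemma. Since $M$ is Cartier, this order is at least $1$.

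By \eqref{eq:tau} on $S_1$ over $K_0$, all such points $\xi$ lie in the zero set of the $f$-th test ideal. This set has bounded degree and codimension at least $2$. Its limit is defined over $\mathbf K$, so it does not contain the center of $v$. Hence $v(M)=0$ in the first case. In the second case, $v(M)=e\ord_G(M)$, while $v(\Theta)=e\ord_G(\Theta)$ and $A(v)\geq eA(\ord_G)$. The claim follows.

On $S_{\mathbf K'}$, put $\beta(v)=\sup_mv(\tau_m)/m$ and $\chi(v)=A(v)+v(\Theta)-\beta(v)$. By the claim and \eqref{eq:tau}, we have $\chi\geq1$ and $v(\tau_m)\geq m\beta(v)-A(v)$ for divisorial $v$. Let $\fc_\bullet$ be the graded sequence generated by the ideals $\tau_{m+1}$, placed in degree $m$. Then $\beta-\chi\leq v(\fc_\bullet)\leq\beta$. So the function $\chi'(v)=A(v)+v(\Theta)-v(\fc_\bullet)$ satisfies $1\leq\chi'\leq2\chi$ on divisorial valuations.

The function $\chi'$ vanishes at no quasi-monomial valuation $v$. Indeed, it is homogeneous and locally Lipschitz on an open cone of monomial valuations containing $v$. By Dirichlet's theorem, there are non-zero integral points arbitrarily close to the ray through $v$, and $\chi'\geq1$ at these points.

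By Theorem~\ref{thm:JM} with $\mathfrak q=\cO(-\Theta)$, there is $\gamma_0>0$ with $\chi'\geq2\gamma_0(A+v(\Theta))$. Thus $\beta\leq(1-\gamma_0)(A+v(\Theta))$. For large $j$ and small $\gamma$, it follows that $\cO(-\Theta)$ lies in the multiplier ideal of $\tau_{j+1}^{1/j}\cdot\cO(-\gamma B)$.

Spread these data out over a finitely generated ring. By \cite[Theorem 6.8]{HY03}, test ideals equal multiplier ideals over all closed points of a dense open set. One inclusion always holds, so Nakayama's lemma extends the equality to all geometric points of positive characteristic of this set. Almost all members of the sequence arise from such points, a contradiction.
\end{proof}

\subsection{Classes made of a base divisor and a fixed divisor}

\begin{proposition}\label{prop:rigid}
For every $C_0\geq1$ there are $t_0$ and $p_0$, depending only on $n$ and $C_0$, with the following property. Let $p\geq p_0$, and let $\pi\colon X\dashrightarrow Y$ be a separable fibration with $0<f<n$. Let $N$ be a nef and big $\QQ$-divisor on $Y$. Suppose that $L=N_X+E$ is big, that $E$ is $L$-fixed, and that $P^f\cdot Z_x\leq C_0\,\eps(L)^f$ for all nef $P\preceq L$. Then $\eps(N)<t_0\,\eps(L)$.
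\end{proposition}

\begin{proof}
We may assume that $\eps(N)\geq\eps$. After scaling, $N$ is an effective Cartier divisor, $E$ is integral, and $L$ is large. We regard $R_m$ as a subspace of $K$ containing $1$. In this proof, $C$ may depend on $C_0$.

Let $X'$ be a normal model that maps to $Y$ and on which $H=\Mov(R_1)$ is free. We represent $H$ by the member defined by $1$. Let $F$ be the generic fiber of $X'\to Y$, and put $M=-K_X|_F$. Let $\alpha=H^{f-1}\cdot Z_x/\eps^{f-1}$, which is a test class. The hypothesis gives $\deg_\alpha L\leq C\eps$. By Lemma~\ref{lem:theta}, $\int\vartheta\,d\alpha\leq C$.

\textbf{Step 1:} We bound the $\alpha$-degrees of $M$, of $K_{X'/X}$, and of the reduced support of $H$.

Wronskians show that $-K_X\preceq CL/\eps$. So $M\cdot\alpha\leq C$.

Let $G$ be a prime divisor with $G\cdot\alpha>0$. Let $v=\ord_G$, let $a_G$ be its discrepancy over $X$, and let $\xi$ be a generic point of $G$. The map defined by $\pi$ and $H$ is quasi-finite at $\xi$. So a vertical curve through $\xi$ has $H$-degree at least its multiplicity. Any other curve through $\xi$ has $\pi^*N$-degree at least $\eps$ times its multiplicity. Thus $H+\pi^*N/\eps$ has Seshadri constant at least $1$ at $\xi$.

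After a small ample perturbation, the $m$-th multiple of this class generates $m$-jets at $\xi$. Take a Wronskian of order $m$ that does not vanish along $G$ on $X'$, and view it as a section on $X$. Its $\bv$ is non-negative. In the limit, this reads
\[
a_G\leq(n+1)\big(\bv(g_0)+\bv(1)/\eps\big),
\]
where $1\in R_1$. Hence $K_{X'/X}\cdot\alpha\leq C$.

A horizontal component $G$ of $H$ is either exceptional over $X$ or a component of $E$. In the first case $a_G\geq1$. In the second case $\vartheta(\ord_G)\geq1/(2n)$, by Corollary~\ref{cor:fixed}. So the reduced support of $H$ has degree at most $C$.

\textbf{Step 2:} We construct a bounded smooth model of $F$.

Let $D=\lceil10nH/\eps\rceil|_F$ and $V=H^0(F,K_{X'/X}+D)\subset K$. We have $K_{X'/X}|_F\sim K_F+M$. We show that $V$ is birational, following \cite{MS14}. On a dense open subset of $F$, the Seshadri constants of $10nH/\eps$ exceed $4n$. Let $\fm$ and $\fm'$ be the ideals of two separable closed points of this subset, possibly equal. For $Q\gg0$, the sections of $K_F+QM+\lfloor10nQ/\eps\rfloor H$ generate all jets modulo $(\fm\fm')^{[Q]}$. Their Frobenius traces lie in $V$ and generate all jets modulo $\fm\fm'$.

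We have $(H/\eps)^f\cdot Z_x\geq3^{-f}$. By Step 1 and the Hodge index inequalities, $(\Mov(V)+M)^f\leq C$. In particular, the image of $F$ under $V$ is a geometrically integral variety of bounded degree.

Such varieties, together with a hyperplane section, are parametrized by a scheme of finite type over $\mathbb{Z}$. Resolution in characteristic $0$ and Noetherian induction give bounded resolutions for all of them outside finitely many characteristics. So, for $p\geq p_0$, we obtain a smooth projective $K_0$-variety $S$ with function field $K$ on which $\Mov(V)$ is free. We also obtain a bounded multiple $B$ of the polar divisor of $V$, and a very ample divisor $H'\leq B$.

Let $\Theta\geq0$ be the sum of the prime divisors of $S$, weighted by their discrepancies over $X$. Then $\Theta\sim K_S+M_S$. The log discrepancy of $v$ over $X$ is $A(v)+v(\Theta)-v(M)$, and it is at least $1$. So Proposition~\ref{prop:threshold} applies with $d\leq C$. It gives an integer $j$ and a constant $\gamma\geq1/C$.

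\textbf{Step 3:} We estimate the relative Frobenius trace.

Fix a non-zero form $\eta$ of top degree on $Y$. It identifies rational sections of $\omega_X$ and of $\omega=\omega_S$. Let $\cV_{i,a}$ be the $\overline{K_0}$-span of the rational sections of $\omega_X^{-i}$ whose poles outside $E$ are bounded by $aN_X$. By (V3), $\cV_{0,a}$ is spanned by $R_a$. The horizontal poles on $X$ of elements of $V$ lie in $E$, and $N$ is big. So $V\subset\cV_{0,a}$ for some $a$.

Let $\Tr$ be the trace of the $Q$-th power Frobenius of $\overline S$, mapping $\omega^{1-Q(i+1)}$ to $\omega^{-i}$. Put $\delta=2n/\eps(N)$. We claim that
\begin{equation}\label{eq:trace}
s\in\cV_{Q(i+1)-1,\,a}\ \Longrightarrow\ \Tr(s)^Q\in\cV_{Qi,\,a+\delta Q+O(1)},
\end{equation}
where $O(1)$ is independent of $Q$.

The map $s\mapsto\Tr(s)^Q$ is $\overline{K_0}$-linear, so we may take $s$ to be one of the spanning sections. Let $G\not\subset E$ be a prime divisor of $X$. The ring $\cO_0=\cO_{X,G}\cap K_0$ is $K_0$ or a divisorial valuation ring. Choose \'etale coordinates $u_1,\dots,u_{n-f}$ for it.

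On $X\times X$, multiply the pull-back of $s$ from the second factor by $\prod(1\otimes u_h-u_h\otimes1)^{Q-1}$. Then apply the functional on jets modulo $I^{[Q]}$ that is the Frobenius pull-back of the trace of $X$. In a $p$-basis of $K$ extending $u$, this takes the Hasse derivative of order $Q-1$ in each of the remaining variables. So the result is $\Tr(s)^Q\,(du/\eta)^{Q-1}$, where $du=du_1\wedge\dots\wedge du_{n-f}$. The operation is $K_0$-linear and preserves regularity along $G$. Hence the result has a pole along $G$ no worse than $aN_X$.

Wronskians of multiples of $N$ give a pluricanonical form $\phi\,\eta^{Q-1}$, with $\phi\in K_0^*$, whose poles are bounded by $(\delta Q+O(1))N$ on every normal model of $Y$. Then $\phi\Tr(s)^Q$ satisfies the required bound at every $G$. This proves \eqref{eq:trace}.

\textbf{Step 4:} We define heights.

Let $\mathcal F=\fa\cdot\omega^{-i}(D_1)$ be a fractional ideal of $\omega^{-i}$ on $\overline S$. Define $\hgt(\mathcal F)$ as the infimum of $a/m$ such that $\mathcal F^m$ lies in the integral closure of the sheaf generated by finitely many elements of $\cV_{im,a}$. Put $h=\hgt(\cO(H'))$. It is finite, because $H'\leq B$. Since $(H')^f\geq1$, the hypothesis on fiber degrees gives
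\begin{equation}\label{eq:h}
h\geq1/(C_0\eps).
\end{equation}

Let $i\geq1$, $i'\geq0$ and $t=(i'+1)/i$, and let $\lambda>f$ be rational. We claim that
\begin{equation}\label{eq:height}
\hgt\Big(\omega^{-i'}\otimes\tau\big(\fa^t\cdot\cO(tD_1+\lambda H')\big)\Big)\leq t\hgt(\mathcal F)+\lambda h+\delta.
\end{equation}
Here test ideals are extended to non-effective twists by the projection formula.

Choose $m$, a finite-dimensional space $V'\subset\cV_{im,a'}$ and a space $\cV_{0,a''}$ that nearly compute the two heights on the right. By finiteness of integral closure, there is a function $c\neq0$ with $c\,H^0(bmH')\subset\cV_{0,\,ba''+O(1)}$ for all $b$. Fix a non-zero section $\mu$ of $-K_X+m_1L$. Write $Q(i'+1)-1=imb'+b''$ with $0\leq b''<im$, and put $b=\lfloor\lambda Q/m\rfloor$. Then
\[
\mu^{b''}(V')^{b'}\cdot c\,H^0(bmH')\subset\cV_{Q(i'+1)-1,\;Q(ta'+\lambda a'')/m+O(1)}.
\]
For $Q\gg0$, the Frobenius direct image of $\cO(bmH')$ is $0$-regular, because $\lambda>f$. So it is globally generated. The traces of the displayed sections therefore generate the trace of the sheaf that those sections generate. For $Q\gg0$, this trace contains the test ideal in \eqref{eq:height}, since test ideals are unaffected by integral closure and by fixed factors \cite{BMS08}. Now \eqref{eq:trace} gives \eqref{eq:height}.

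\textbf{Step 5:} We conclude.

By Notation~(\ref{twist}), there is a fixed effective divisor $G$ on $S$ such that $\fa_i\cdot\omega^{-i}(i\Theta-G)$ has height at most $m_1$ for all $i$. Apply \eqref{eq:height} with $i'=j$ and $\lambda=f+1$, and let $i\to\infty$ through divisible values. We get
\[
\hgt\Big(\tau_{j+1}\cdot\omega^{-j}\big((j+1)\Theta+(f+1)H'\big)\Big)\leq(f+1)h+\delta.
\]
Apply \eqref{eq:height} to this sheaf, with $i'=0$ and $\lambda=2f+2-\gamma-(f+1)/j$. Since $H'\leq B$, the resulting test ideal contains $\cO((2f+2)H')$, by Proposition~\ref{prop:threshold}. Therefore
\[
(2f+2)h\leq(2f+2-\gamma)h+2\delta.
\]
So $h\leq C/\eps(N)$. Together with \eqref{eq:h}, this gives $\eps(N)\leq C\eps$.
\end{proof}

\subsection{A fixed point argument}

\begin{proof}[Proof of Theorem~\ref{thm:balanced}]
We use Theorem~\ref{thm:fib} with two functions $T$. The first is $T(R)=2t_0(2^nC_0(R))$, where $t_0$ comes from Proposition~\ref{prop:rigid}. Let $R_1'$ be the resulting bound. The second is the constant function $T=100R_1'$. Let $R_1$ and $c_1$ be the resulting constants. We take $p$ large enough for all these applications.

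Let $X$ be defined over $\Fq$. A Galois invariant rational class has a multiple represented by a line bundle over $\Fq$. So it suffices to reach a contradiction from the assumption that $w(L)>R_1\eps(L)$ for all invariant big rational classes $L$.

Fix a very ample $H$ over $\Fq$, and put $\deg D=D\cdot H^{n-1}$. Write $L=P_\sigma(L)+N_\sigma(L)$ for the divisorial Zariski decomposition, where $N_\sigma(L)=\sum\sigma_G(L)G$.

\textbf{Step 1:} We attach a base class $\Phi(L)$ to each invariant big real class $L$.

For rational $L$, apply Theorem~\ref{thm:fib} with the second function. The fibration is Galois invariant by (d). Averaging over conjugates, we get a nef and big divisor $N^L$ on a model of its base. It satisfies (a), the class $N^L_X$ is invariant, and $\deg N^L_X\geq c_1w(L)$ by (b).

The open sets $U_L=\{L':L/2\prec L'\prec2L\}$ cover the invariant big cone. If $U_L$ meets $U_{L'}$, then $L/4\prec L'\prec4L$. By (d), the fiber for the class with the smaller value of $R$ is then contained in the other fiber. So the two fibrations are nested.

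Using a partition of unity, combine the classes $N^L_X$ into a continuous map $\Phi$. It satisfies
\[
\Phi(L)\preceq2L,\qquad\deg\Phi(L)\geq c_1w(L)/2.
\]

\textbf{Step 2:} We find $L$ such that $\Phi(L)+N_\sigma(L)$ is big.

Suppose there is none. Let $\mathcal P$ be the compact convex set of invariant pseudo-effective classes of degree $1$. Put $H_0=H/\deg H$ and $\Psi=\Phi/\deg\Phi$. Then $\Psi$ maps the interior of $\mathcal P$ to its boundary. In particular, $\mathcal P$ is not a point.

For $0<t<1$, put $\mathcal P_t=H_0+t(\mathcal P-H_0)$. Send $L\in\mathcal P_t$ to the point where the ray from $\Psi(L)$ through $H_0$ leaves $\mathcal P_t$. Brouwer's theorem gives $L_t\in\partial\mathcal P_t$ and $a_t\in(0,1)$ with
\[
H_0=a_tL_t+(1-a_t)\Psi(L_t).
\]
Put $w_t=w(L_t)\leq1$. By Step 1, $c\,w_tH_0\preceq L_t$, with $c>0$ independent of $t$. As $t\to1$, the class $L_t$ approaches $\partial\mathcal P$. Hence $w_t\to0$.

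For nef $P\preceq L_t$, we have
\[
n\,P\cdot(c\,w_tH_0)^{n-1}\leq\vol(2L_t)\leq(2w_t)^n.
\]
So $P_\sigma(L_t)\to0$. For $t$ near $1$, the class $H_0-a_tP_\sigma(L_t)$ is therefore big. It equals $a_tN_\sigma(L_t)+(1-a_t)\Psi(L_t)$, a contradiction.

\textbf{Step 3:} We reduce to Proposition~\ref{prop:rigid}.

Take $L$ as in Step 2, and let $E$ be the reduced support of $N_\sigma(L)$. Choose a rational $L_1$ near $L$ such that $E$ is $L_1$-fixed. The fibrations contributing to $\Phi(L)$ are nested. Let $\pi\colon X\dashrightarrow Y$ be the one with the smallest fibers. Let $N$ be the sum of its base divisor and the average of all the contributing base divisors. Then
\[
N_X\preceq4L_1,\qquad\eps(N)\geq50R_1'\,\eps(L_1).
\]
The class $L_2=N_X+\lambda E$ is big for $\lambda>0$. By (V3), the sections of its multiples come from those of $5L_1$. So $\eps(L_2)\leq5\eps(L_1)$, and $E$ is $L_2$-fixed for $\lambda\gg0$. In particular,
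\[
w(L_2)\geq\eps(N)>R_1'\,\eps(L_2).
\]

Apply Theorem~\ref{thm:fib} to $L_2$ with the first function. We obtain $R\leq R'_1$, a separable fibration $\pi'\colon X\dashrightarrow Y'$ of relative dimension $f$, and a divisor $N'$ on $Y'$. Since $\eps(N)>R\,\eps(L_2)$, the locus $\Bs(x,R\,\eps(L_2))$ lies in the fiber of $\pi$ near $x$. By (d), $\pi$ factors through $\pi'$. So $N+N'$ is a nef and big divisor on a model of $Y'$.

Put $L_3=(N+N')_X+\lambda'E$ with $\lambda'\gg\lambda$. Then $L_2\preceq L_3\preceq2L_2+\lambda'E$. By (V3), $E$ is $L_3$-fixed, and $\eps(L_2)\leq\eps(L_3)\leq2\eps(L_2)$. Also, every nef $P\preceq L_3$ satisfies $P\preceq2L_2$. Hence
\[
P^f\cdot Z'_x\leq2^nC_0(R)\,\eps(L_3)^f,\qquad\eps(N+N')\geq t_0(2^nC_0(R))\,\eps(L_3),
\]
where $Z'_x$ is the fiber of $\pi'$. This contradicts Proposition~\ref{prop:rigid}. The theorem follows with $\rho_n=R_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
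Put $p_n=\max\{p'_n,\,q(n,\rho_n)\}$. Theorem~\ref{thm:balanced} gives a $\rho_n$-balanced big line bundle. Since $q\geq p\geq p_n$, Theorem~\ref{thm:points} gives a rational point.
\end{proof}

\end{document}
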